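\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Superexponential decay in periodic flows]{Carleman Estimates and Superexponential Decay in Smooth Time-Periodic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth time-periodic incompressible flows on the torus, in any dimension $d \geq 2$, in which a passive scalar decays faster than every exponential. For each diffusivity such flows are dense in the $C^\infty$ topology. It follows that the Floquet solutions of a periodic advection-diffusion equation need not be complete. The proof is based on Carleman estimates near a limiting weight and on complex geometrical optics solutions.
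\end{abstract}

\maketitle

\section{Introduction}

This article is about how fast a smooth flow can dissipate a passive scalar. The scalar solves
\begin{equation} \label{ad}
\partial_t \theta + b \cdot \nabla \theta = \kappa \Delta \theta \quad \text{on } \T^d = \R^d/2\pi\Z^d,
\end{equation}
where $\kappa > 0$ and $b(t,x)$ is real and divergence free. By the energy identity, the decay is at most exponential as long as the length scale $\norm{\theta}_{L^2}/\norm{\nabla\theta}_{L^2}$ stays bounded below. Reasoning that goes back to Batchelor \cite{batchelor} predicts such a smallest scale, and it has been conjectured that a flow with bounded derivatives cannot produce faster than exponential decay, see \cite{milesdoering}, \cite{rowan}. Exponential lower bounds hold for steady flows and for certain random flows \cite{hpry}. The general lower bound is double exponential \cite{poon}.

For time-periodic flows, which are the standard models of chaotic mixing, the question belongs to an older one. Here $\theta$ is expected to approach a Floquet solution, or strange eigenmode \cite{pierrehumbert}. Floquet theory for parabolic equations is available for scalar equations on an interval \cite{clm} and under spectral gap conditions \cite{liuhaller}, but its validity in several space dimensions is a long-standing problem. We refer to \cite[Chapter 5]{kuchment}.

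The counterexamples that we know of lie outside this setting. Floquet theory can fail for abstract parabolic equations \cite{kuchment}, \cite{ekz} and for systems on the circle \cite{kostiankozelik}. Superexponential decay occurs for heat equations with complex, nonperiodic lower order terms \cite{meshkov}, \cite{klp}. The closest work is that of Rowan \cite{rowan}, who obtains superexponential decay in \eqref{ad} with a bounded flow on $\T^2$, a Lipschitz flow on $\T^3$, and a spatially smooth flow on $\T^4$. These flows are not periodic in time.

Our purpose is to show that both expectations fail for smooth periodic flows, already in two dimensions and near any given flow. Let $\mathcal F$ be the space of real divergence free fields in $C^\infty(\R\times\T^d)^d$ with period $1$ in $t$, with the $C^\infty$ topology.

\begin{thm} \label{thm:decay}
Let $d \geq 2$, $\kappa > 0$ and $p > 1$. For a dense set of $b \in \mathcal F$, the equation \eqref{ad} has a real solution $\theta \in C^\infty([0,\infty)\times\T^d)$, not identically zero, with
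\[
\norm{\theta(t)}_{L^2(\T^d)} \leq e^{-t^p}, \quad t \geq 0.
\]
\end{thm}

A Floquet solution of \eqref{ad} is one of the form $e^{\lambda t}\sum_{j=0}^n t^j\theta_j(t,x)$, with $\lambda$ complex and each $\theta_j$ of period $1$ in $t$.

\begin{thm} \label{thm:floquet}
Let $d \geq 2$ and $\kappa > 0$. For a dense set of $b \in \mathcal F$, the initial values of the Floquet solutions span a subspace whose closure has infinite codimension in $L^2(\T^d)$.
\end{thm}

The flows depend on $\kappa$ and the initial data are special. We make no claim about generic or real analytic flows.

Part of the method comes from inverse problems. Building on \cite{ksu}, Salo and Tzou \cite{salotzou} perturb a limiting Carleman weight so that a degenerate commutator becomes positive and dominates the lower order terms. They obtain solvability by duality, transfer it to Sobolev norms with a second small parameter, and construct complex geometrical optics (CGO) solutions after splitting the coefficients as $A^\sharp + A^\flat$. We follow them in using a positive commutator and duality, and our norms and splitting of the flow resemble theirs. The linear weights $\lambda t$ are limiting for the heat operator, since the symmetric and skew parts of $\partial_t - \kappa\Delta - \lambda$ commute. Superexponential decay requires bending the weight in the direction that is bad for solvability. However, on a narrow set of frequencies the shear of the flow contributes a larger term of the good sign. There we obtain a Carleman estimate and CGO solutions concentrated on short time intervals.

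A sum of these solutions decays at the required rate and solves \eqref{ad} approximately. As in the constructions of Pli\'s \cite{plis} and Meshkov \cite{meshkov}, the error is then absorbed into the coefficients. The main difficulty is periodicity: a correction to $b$ made for one period acts in all the others. We use several CGO solutions at each point and choose their frequencies at random, so that every error can be removed by a correction whose side effects fall where the equation can be solved.

The article is organized as follows. Section 2 contains the Carleman estimate and the solvability results, and Section 3 the CGO solutions. In Section 4 we solve the linearized problem. Theorems \ref{thm:decay} and \ref{thm:floquet} are proved in the last two sections.

\section{Carleman estimates}

We write $\norm{\,\cdot\,}$ for the norm of $L^2(\R\times\T^d)$. The operators $\nabla$ and $D = -i\nabla$ act in $x$. The spectrum of a function is the set of $\zeta \in \Z^d$ for which its Fourier coefficient in $x$ does not vanish identically. Let $m \geq p$ be an integer and put
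\[
\tau(t) = t^m, \qquad \delta = \frac{1}{2m}, \qquad \sigma = \frac{1}{100}, \qquad H = d+10.
\]
Thus $\tau' = m\tau^{1-2\delta}$. The substitution
\begin{equation} \label{subst}
\theta = \exp\big(-\kappa t^{2m+1}/(2m+1)\big)\,u
\end{equation}
turns \eqref{ad} into $P_b u = 0$, where
\[
P_b = \partial_t + b\cdot\nabla + \kappa(-\Delta - \tau(t)^2).
\]
We will solve this equation for $t > J_0$, with $u$ of polynomial growth.

A constant $C$ in an exponent always depends only on $d$. The parameters are chosen in the following order. First $\delta$ is small and $L$ is large, depending on $d$. Next $N_0$ is a large multiple of $4$, depending on $\delta$ and $L$. The integer $J_0$ is chosen last, so that $\tau$ is as large as we wish. Constants implied by $\lesssim$ and $O(\,\cdot\,)$ may depend on $\kappa$, on the flow $b_0$ below and on the parameters other than $J_0$, but not on $\tau$.

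For $j = 1,\ldots,d+2$ let $e_j = (1,j,0,\ldots,0)$, and define the averaged shears
\[
U_j(t,x) = \frac{1}{2\pi\abs{e_j}}\int_0^{2\pi} e_j\cdot b(t,x+se_j)\,ds.
\]

\begin{lemma} \label{lemma:generic}
The flows for which $\nabla U_1,\ldots,\nabla U_{d+2}$ have no common zero are dense in $\mathcal F$.
\end{lemma}
\begin{proof}
Let $e_j^\perp = (-j,1,0,\ldots,0)$, and add to $b$ the divergence free field
\[
\sum_j e_j\big(\lambda_j\cos(e_j^\perp\cdot x) + \lambda_j'\sin(e_j^\perp\cdot x)\big).
\]
Since $e_i\cdot e_j^\perp = i-j$, the $j$th term changes only $U_j$. The map $(t,x,\lambda,\lambda') \mapsto (e_j^\perp\cdot\nabla U_j)_j$ is therefore a submersion into $\R^{d+2}$. Its zero set has dimension $2(d+2)-1$, and projects to a null set of parameters $(\lambda,\lambda')$.
\end{proof}

Fix such a flow $b_0$, and $c_0 > 0$ with $\max_j\abs{\nabla U_j} \geq 2c_0$ everywhere. We call $b \in \mathcal F$ \emph{admissible} if it has the same functions $U_j$ as $b_0$ and $\norm{b-b_0}_{C^{N_0+4}} \leq 1$.

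A \emph{site} consists of a time $t_0 \geq J_0$ and a closed line $x_0 + \R e_j$ with $\abs{\nabla U_j(t_0,x_0)} \geq c_0$. At a given site write $\tau = \tau(t_0)$ and $U = U_j$. We use orthonormal coordinates $x = (x_1,x')$ centred at $x_0$, with the first axis along $e_j$ and the second along $-\nabla U(t_0,x_0)$. These are coordinates on the cylinder $\R^d/2\pi\Z e_j$, which covers $\T^d$, and $U$ is independent of $x_1$. Set
\[
\Lambda = \tau^{1-\delta/2}, \qquad T = \Lambda(t-t_0), \qquad Y = (Y_2,\ldots,Y_d) = \tau^{\delta/2}x'.
\]
The \emph{core} of the site is $\{\abs T,\abs Y \leq 1\}$, and its \emph{box} is $\{\abs T,\abs Y \leq \tau^{\delta/4}\}$. The box embeds in $\R\times\T^d$, and we denote its time interval by $I$. A \emph{frequency} for the site is a vector $\xi$ such that, in these coordinates,
\begin{equation} \label{freq}
\begin{gathered}
\abs\xi = \tau, \qquad 0 < \xi_1 \in \abs{e_j}^{-1}\Z, \qquad \tau^{1-\delta} \leq \xi_2 \leq 2\tau^{1-\delta}, \\
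\xi_l \in \Z \ \text{ and } \ \abs{\xi_l} \leq \tau^{1-2\delta} \quad \text{for } l \geq 3.
\end{gathered}
\end{equation}
The corresponding wave on the cylinder is $E = \exp(i\xi\cdot x - i\xi_1U(t_0,0)t)$.

Let $b = (b_1,b')$ be admissible. Let $\phi$ solve the transport equation $2\kappa\partial_1\phi = b_1 - U$ and have mean zero in $x_1$. It is a weighted average of translates of $b_1$, so its derivatives are bounded by those of $b$. A computation gives
\begin{equation} \label{conj}
(e^\phi E)^{-1}P_b\,e^\phi E = \Lambda(Q_0 + Q_1 + R),
\end{equation}
where
\begin{align*}
Q_0 &= \partial_T + \nu D_{Y_2} - i\mu Y_2, \\
\Lambda Q_1 &= i\xi_1\widetilde U + iUD_1 + \kappa\Big(2\sum_{l\neq2}\xi_lD_l + \sum_l D_l^2\Big) + \kappa(\tau^2 - \tau(t)^2), \\
\Lambda R &= i(b' - 2\kappa\nabla'\phi)\cdot(\xi'+D') + \partial_t\phi + b\cdot\nabla\phi - \kappa(\Delta\phi + \abs{\nabla\phi}^2).
\end{align*}
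Here $\nu = 2\kappa\xi_2\tau^{\delta-1}$ and $\mu = \xi_1\abs{\nabla U(t_0,0)}/\tau$ lie between positive constants, and
\[
\widetilde U = U - U(t_0,0) - x\cdot\nabla U(t_0,0) = O(\abs{x'}^2 + \abs{t-t_0}).
\]

To work on the whole cylinder we truncate these operators. Fix a real $\rho \in C_c^\infty(\R)$ with $\rho(z) = z$ on $[-1,1]$. Truncating $z$ at height $r$ means replacing it by $r\rho(z/r)$. In $Q_1$ we truncate $T$ and each $Y_l$ at height $\tau^{\delta/4}$. In both $Q_1$ and $R$ we truncate each $D_l$ at height $\tau^{1-2\delta}$. From now on $Q_1$ and $R$ denote the truncated operators, $Q = Q_0+Q_1$, and $\norm{\,\cdot\,}_0$ is the norm of $L^2(dT\,dx_1\,dY)$.

\begin{lemma} \label{lemma:carleman}
One has $\norm a_0 \lesssim \norm{Q^*a}_0$ for all Schwartz functions $a$.
\end{lemma}
\begin{proof}
The operator $Q$ commutes with $D_1$. On a fixed Fourier mode in $x_1$,
\begin{equation} \label{qone}
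Q_1 = f_1(T,Y) + f_2(D_Y),
\end{equation}
where $f_2$ is real and all derivatives of $f_1,f_2$ of positive order are $O(\tau^{-\delta/4})$, uniformly in the mode. Indeed, the four terms of $Q_1$ contribute $O(\tau^{-\delta/4})$, $O(\tau^{-2\delta})$, $O(\tau^{-\delta})$ and $O(\tau\tau'/\Lambda^2) = O(\tau^{-\delta})$ to these derivatives. Write $Q = A+iB$, with
\[
A = \nu D_{Y_2} + f_2(D_Y) + \mathrm{Re}\,f_1, \qquad B = D_T - \mu Y_2 + \mathrm{Im}\,f_1.
\]
Then
\[
\norm{Q^*a}_0^2 = \norm{Aa}_0^2 + \norm{Ba}_0^2 - (i[A,B]a|a).
\]
The commutator involves $f_1,f_2$ only through their derivatives. By the composition formula and the Calder\'on--Vaillancourt theorem \cite[Chapter 7]{ds}, we have $-i[A,B] = \nu\mu + O(\tau^{-\delta/4})$ in operator norm. The estimate follows.
\end{proof}

As in \cite[Section 4]{salotzou}, we need solvability in norms with a second parameter. For $N \geq 2$ and $\tau^{\delta/2} \leq K \leq \tau^{1-3\delta}$ put
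\[
\norm a_{N,K} = \sum_{\abs\gamma,\abs{\gamma'}\leq N}\ \sum_{l\leq2}\norm{(T,Y)^\gamma\,\partial_T^l(K^{-1}\partial_x)^{\gamma'}a}_0.
\]
We say that $b$ is \emph{$(N,K)$-regular} if the fields $(K^{-1}\partial_x)^\gamma b$, $\abs\gamma \leq N$, are $O(1)$ in $C^4(\R\times\T^d)$. Admissible flows have this property when $N \leq N_0$. In statements that assume it for larger $N$, the implied constants and the required size of $\tau$ may depend on $N$ and on these bounds.

Let $\chi$ be a fixed cutoff function of $\tau^{-\delta/4}(T,Y)$, supported in the box and equal to $1$ on the box of half the size. We regard $\mathcal Ea = \chi e^\phi Ea$ as a function on $\R\times\T^d$.

\begin{prop} \label{prop:solve}
Let $b$ be admissible. Then $Q+R$ has a right inverse $G_b$ on $L^2$. If $b$ is $(N,K)$-regular, then
\begin{gather}
\norm{G_ba}_{N,K} \lesssim \norm a_{N,K}, \label{gbound} \\
\norm{P_b\mathcal Ea - \Lambda\mathcal E(Q+R)a} \lesssim \tau^{C-\delta N/4}\norm a_{N,K}. \label{trunc}
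\end{gather}
Moreover, for any $f = Ea$ supported in the box there is $v$, supported in the box, with
\begin{equation} \label{local}
\norm v + \norm{\nabla v} \lesssim \tau^C\norm a_{N,K}, \qquad \norm{P_bv-f} \lesssim \tau^{C-\delta N/4}\norm a_{N,K}.
\end{equation}
The same holds for $f = \overline Ea$.
\end{prop}
\begin{proof}
Take $Q^*$ to be the closure from Schwartz functions, and $Q$ to be its adjoint. Consider the self-adjoint operator
\[
\mathcal D = \begin{pmatrix} 0 & Q \\ Q^* & -1 \end{pmatrix}.
\]
If $\mathcal D(z,v) = (f,g)$, then $v = Q^*z-g$ and $\norm{Q^*z}_0^2 = (f|z) + (g|Q^*z)$. By Lemma \ref{lemma:carleman}, $\mathcal D$ is bounded below, and so it has an inverse of norm $O(1)$. The second component $Gf$ of $\mathcal D^{-1}(f,0)$ satisfies $QGf = f$.

Conjugate $\mathcal D$ by a phase space translation in the variables $(T,Y)$. By \eqref{qone} this adds a bounded operator that depends smoothly on the translation, with all derivatives $O(1)$. The conjugate of $\mathcal D^{-1}$ then has derivatives $O(1)$ at the zero translation. In other words, all iterated commutators of $G$ with $T,Y,D_T,D_Y$ have norm $O(1)$. Also $G$ commutes with $D_1$, and $K^{-1}\partial_{x'} = (\tau^{\delta/2}/K)\partial_Y$. Hence $G$ is uniformly bounded in each norm $\norm{\,\cdot\,}_{N,K}$.

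In this norm, and in $L^2$, the operator $R$ is $O(\tau^{1-\delta}/\Lambda) = O(\tau^{-\delta/2})$. We may therefore take $G_b = G(1+RG)^{-1}$, and \eqref{gbound} follows.

By \eqref{conj}, the error in \eqref{trunc} has two sources. The commutator with $\chi$ is supported where $\abs{(T,Y)} \geq \tau^{\delta/4}/2$. The truncation of $D$ affects only frequencies larger than $\tau^{1-2\delta} \geq \tau^\delta K$. Both contributions have the stated size, and the truncation of $T$ and $Y$ has no effect in the box.

Finally, $v = \mathcal EG_b(\Lambda^{-1}e^{-\phi}a)$ satisfies \eqref{local}, since $(1-\chi)f$ obeys the same error bound. The last assertion holds because $P_b$ is real.
\end{proof}

Away from the sphere $\abs\zeta = \tau$, the linear weight is enough.

\begin{lemma} \label{lemma:elliptic}
Let $b$ be admissible, $t_0 \geq J_0$ and $\tau = \tau(t_0)$. Suppose that $f \in L^2$ is supported in $\abs{t-t_0} \leq \tau^{\delta-1}$ and has spectrum in $\{\abs{\abs\zeta-\tau} \geq \tau^{2\sigma}\}$. Then there is $v$, supported in $\abs{t-t_0} \leq 2\tau^{\delta-1}$, such that for every $N$
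\[
\norm v + \norm{\nabla v} \leq \norm f, \qquad \norm{P_bv-f} \leq C_N(1+\norm b_{C^N})\tau^{-\sigma N}\norm f.
\]
\end{lemma}
\begin{proof}
Let $\tilde b$ be a smooth truncation of $b$ to spatial frequencies at most $\tau^\sigma$, so that $\norm{b-\tilde b}_{L^\infty} \leq C_N\norm b_{C^N}\tau^{-\sigma N}$. If $\abs{\abs\zeta-\tau} \geq \tau^{2\sigma}/2$, the number $\lambda_\zeta = \kappa(\abs\zeta^2-\tau^2)$ satisfies $\abs{\lambda_\zeta} \gtrsim \tau^{2\sigma}(\abs\zeta+\tau)$. On such modes let $G_0$ be convolution with the decaying fundamental solution of $\partial_t+\lambda_\zeta$, cut off at $\abs t = \tau^{-1-\sigma}$. Then
\[
\tau\norm{G_0g} + \norm{\nabla G_0g} \lesssim \tau^{-2\sigma}\norm g,
\]
and the cutoff causes an error $O(e^{-c\tau^\sigma})$. We have $\tau(t)^2-\tau^2 = O(\tau)$ for $\abs{t-t_0} \leq 2\tau^{\delta-1}$. On this interval it follows that $P_{\tilde b}G_0 = 1-S$ with $\norm S \lesssim \tau^{-2\sigma}$.

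Each application of $S$ enlarges the spectrum by at most $\tau^\sigma$ and the time support by at most $\tau^{-1-\sigma}$. With $n = \lfloor\tau^\sigma/2\rfloor$ we can thus set $v = G_0\sum_{j<n}S^jf$. Then $P_bv-f = (b-\tilde b)\cdot\nabla v - S^nf$, which proves the lemma.
\end{proof}

\section{CGO solutions}

The sign of the commutator also gives $Q_0$ a Gaussian null solution, as in H\"ormander's construction \cite{hormander}. We use it as the leading amplitude. For a function $w = Ea$, let $w^\circ$ be its projection to the spatial frequencies $\abs{\zeta-\xi} \leq \tau^\sigma$.

\begin{prop} \label{prop:cgo}
Given a site, a frequency and an admissible $b$, there is a function $w = Ea$, supported in the box, with the following properties.
\begin{enumerate}
\item[(a)] $\abs a \gtrsim 1$ on the core, and $\abs{\partial_T^l(\tau^{-\delta/2}\partial_x)^\gamma a} \lesssim 1$ for $l \leq 1$, $\abs\gamma \leq N_0-d$.
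\item[(b)] If $b$ is $(N,K)$-regular, then $\norm a_{N,K} \lesssim 1$ and $\norm{P_bw} \lesssim \tau^{C-\delta N/4}$.
\item[(c)] If $\norm b_{C^{N+4}} \lesssim 1$, then $\norm{w-w^\circ} + \norm{\nabla(w-w^\circ)} \lesssim \tau^{C-\sigma N/2}$.
\end{enumerate}
\end{prop}
\begin{proof}
The function
\[
a_0 = \exp\Big(-\frac{\mu}{4\nu}(Y_2^2+\nu^2T^2) + \frac{i\mu}{2}TY_2 - \sum_{l\geq3}Y_l^2\Big)
\]
satisfies $Q_0a_0 = 0$. It is independent of $x_1$, and $\xi_1\widetilde U/\Lambda$ and its derivatives are $O(\tau^{-\delta/2}(1+T^2+\abs Y^2))$. The formulas for $Q_1$ and $R$ therefore give $\norm{(Q+R)a_0}_{N,K} \lesssim \tau^{-\delta/2}$ whenever $b$ is $(N,K)$-regular. Set
\[
a_1 = -G_b(Q+R)a_0, \qquad w = \mathcal E(a_0+a_1).
\]
This definition does not involve $N$ or $K$, and (b) follows from \eqref{gbound} and \eqref{trunc}.

Take $N = N_0$ and $K = \tau^{\delta/2}$. Sobolev embedding in the variables $(T,Kx_1,Y)$ costs a factor $K^{1/2}$. Hence the derivatives of $a_1$ listed in (a), including $a_1$ itself, are $O(\tau^{-\delta/4})$. This proves (a). For (c), use (b) with the same $K$ and integrate by parts in the Fourier coefficients of $w$. Each derivative gains a factor $K/\abs{\zeta-\xi} \leq \tau^{-\sigma/2}$.
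\end{proof}

We now fix a family of sites. For each $j$ take a grid of times $t_0 \geq J_0$ and of lines parallel to $e_j$, with a small constant spacing in the variables $(T,Y)$, and keep the members that are sites. By the choice of $c_0$, there is a partition of unity on $[J_0,\infty)\times\T^d$ with one function $\eta$ for each site, supported in its core and satisfying $\abs{(\tau^{-\delta/2}\partial_x)^\gamma\eta} \lesssim 1$. An interval of length $\ell \leq 1$ near $t$ contains the times of $O(\tau(t)^{C\delta}(1+\ell\tau(t)))$ sites.

To each site we attach $n_0 = 30(d+4)$ labels $\alpha$, each carrying a frequency $\xi_\alpha$. We also attach the conjugate labels $\bar\alpha$, with $\xi_{\bar\alpha} = -\xi_\alpha$. For a label $\beta$ of either kind, $t_\beta$, $\tau_\beta$ and $I_\beta$ refer to its site. We call $\beta$ a \emph{neighbour} of a site with parameters $\tau$, $I$ if
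\[
\tau^{1/2} \leq \tau_\beta \leq \tau^{1+5\delta} \quad\text{and}\quad I_\beta\cap(I+\Z) \neq \emptyset.
\]
Neighbours have $t_\beta \leq \tau^{3\delta}$, and $O(\tau^{C\delta})$ of them occur in each period. So a site has $O(\tau^{C\delta})$ neighbours in all.

For each nonzero $\zeta \in \Z^d$ fix a real antisymmetric matrix $\Omega_\zeta$ of norm $1$ with $\abs{\Omega_\zeta\zeta} = \abs\zeta$. The next lemma is what allows the flow to be periodic.

\begin{lemma} \label{lemma:choice}
The frequencies can be chosen as follows. For every site and every $\zeta \in \Z^d$ with $\abs{\abs\zeta-\tau} \leq 2\tau^{2\sigma}$, the site has a label $\alpha$ such that, with $q = \zeta-\xi_\alpha$,
\begin{equation} \label{transversal}
\abs{\Omega_\zeta\zeta\cdot\xi_\alpha} \geq \tau^{7/4}, \qquad \abs{q\cdot e_j} \geq \tau^{3\sigma} \ \text{ for all } j,
\end{equation}
and every neighbour $\beta \neq \alpha$ satisfies one of the conditions
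\begin{gather}
\abs{\abs{\xi_\beta+q}-\tau_\beta} \geq \tau^{3\sigma}, \label{off} \\
\abs{\xi_\beta+\zeta} \leq \tau^{1/2}. \label{exceptional}
\end{gather}
Condition \eqref{exceptional} can hold only if $\abs{t_\beta-t_0} < 1/4$.
\end{lemma}
\begin{proof}
The last claim holds because \eqref{exceptional} gives $\abs{\tau_\beta-\tau} \leq 2\tau^{1/2}$. Note also that \eqref{transversal} implies $\abs{\zeta\pm\xi_\alpha} \geq \tau^{3/4}$. Since
\[
\abs{\zeta-2\xi_\alpha}^2-\tau^2 = 2\abs q^2+\tau^2-\abs\zeta^2,
\]
it implies \eqref{off} for $\beta = \bar\alpha$.

Choose the $\xi_\alpha$ independently and uniformly among the vectors \eqref{freq}. There are $\gtrsim \tau^{d-1-C\delta}$ of these on the sphere of radius $\tau$, at mutual distances $\gtrsim 1$. Let $\omega$ be a unit vector. Comparing areas, the probability that $\omega\cdot\xi_\alpha$ lies in a given interval of length $\ell \geq 1$ is $O(\tau^{C\delta}(\ell/\tau)^{1/2})$.

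Fix the site and $\zeta$. A failure of an inequality in \eqref{transversal} is an event of this type with $\ell \lesssim \tau^{3/4}$. Suppose next that $\beta \neq \alpha,\bar\alpha$ is a neighbour, that $\xi_\beta$ is given, and that $z = \xi_\beta+\zeta$ satisfies $\abs z > \tau^{1/2}$. If \eqref{off} fails, then
\[
\abs z^2 - 2z\cdot\xi_\alpha + \tau^2 - \tau_\beta^2 = O(\tau^{1+5\delta+3\sigma}),
\]
which is again such an event. Summing over the possible causes, the label $\alpha$ fails with probability at most $\tau^{-1/10}$, whatever the other frequencies are.

Suppose that all $n_0$ labels of the site fail, and select one cause for each. Draw an arrow from $\alpha$ to another label $\alpha'$ of the site if the cause is $\alpha'$ or its conjugate. At most one arrow leaves each vertex, so the graph can be coloured with three colours. Thus there is a set $\mathcal L$ of $n_0/3$ labels, each of which fails because of \eqref{transversal} or because of a label outside $\mathcal L$ and its conjugates. For fixed $\mathcal L$, these events are independent once the frequencies outside $\mathcal L$ are given. So all labels fail with probability at most $2^{n_0}\tau^{-n_0/30}$.

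There are $O(\tau^d)$ choices of $\zeta$ and $O(\tau^2)$ sites in a period. The total probability of failure is therefore $\lesssim \sum_{n\geq J_0}\tau(n)^{-2}$, which is less than $1$ for large $J_0$.
\end{proof}

From now on the frequencies are fixed in this way.

\section{The linearized problem}

We measure errors by
\[
[f] = \sum_{n\geq J_0}\tau(n)^L\norm f_{L^2([n,n+1]\times\T^d)},
\]
which ignores times before $J_0$. In this section $J \geq J_0$ is an integer, $b$ is admissible, and
\[
w = \sum_{t_\beta<J+1}w_\beta.
\]
Each $w_\alpha$ is given by Proposition \ref{prop:cgo} for some admissible flow, which may depend on $\alpha$, and $w_{\bar\alpha} = \overline{w_\alpha}$. All estimates will be uniform in these choices and in $J$. We wish to solve $P_bv+X\cdot\nabla w = f$ approximately, with $X$ periodic.

Let a site, $\zeta$, $\alpha$ and $q$ be as in Lemma \ref{lemma:choice}. A \emph{correction} at this site is a smooth complex divergence free field of period $1$, supported in the times $I+\Z$, whose spectrum lies within distance $\tau^\sigma$ of $q$. By \eqref{transversal}, adding its real part to a flow does not change the functions $U_j$.

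\begin{lemma} \label{lemma:one}
Consider a site with $t_0 \leq J+1/2$ and partition function $\eta$. Let $f = \eta\,g(t)e^{i\zeta\cdot x}$, where $\norm g_{L^2(\R)} \leq 1$ and $\abs{\abs\zeta-\tau} \leq 2\tau^{2\sigma}$. There are a correction $X$ at this site and a function $v$ supported in $t \leq J+2$ such that
\begin{gather*}
[P_bv+X\cdot\nabla w-f] \lesssim \tau^{L-d-4}, \\
\norm X_{C^l} \leq C_l\tau^{Hl+C} \ \text{ for all } l, \qquad [v]+[\nabla v] \lesssim \tau(J)^{L+C}.
\end{gather*}
\end{lemma}
\begin{proof}
Take $\alpha$ from Lemma \ref{lemma:choice}, and write $w_\alpha = Ea$, $\xi = \xi_\alpha$ and $\Omega = \Omega_\zeta$. We first produce $f$ from $w_\alpha$ alone. If $\psi = g\,e^{i\zeta\cdot x}E^{-1}h$ with $h$ supported in the core, then
\begin{align*}
\Omega\nabla\psi\cdot\nabla w_\alpha &= g\,e^{i\zeta\cdot x}\,\Omega(iqh+\nabla h)\cdot(i\xi a+\nabla a) \\
&= -g\,e^{i\zeta\cdot x}(\Omega\zeta\cdot\xi)\,a\,(h-Sh).
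\end{align*}
Here $S$ is a first order operator in $\tau^{-\delta/2}\partial_x$. By \eqref{transversal} and Proposition \ref{prop:cgo}(a), its coefficients on the core are $O(\tau^{-1/2})$, as are their scaled derivatives up to order $N_0-d-1$. Choose
\[
h = -\sum_{j<N_0/4}S^j\Big(\frac{\eta}{(\Omega\zeta\cdot\xi)\,a}\Big).
\]
Then $\norm{\Omega\nabla\psi\cdot\nabla w_\alpha-f} \lesssim \tau^{-N_0/8}$, and $(\tau^{-\delta/2}\partial_x)^\gamma h = O(1)$ for $\abs\gamma \leq N_0/2$. If $\Pi$ projects to the spatial frequencies within distance $\tau^\sigma$ of $q$, it follows that
\begin{equation} \label{tail}
\norm{\nabla(\psi-\Pi\psi)} \lesssim \tau^{C-\sigma N_0/4}.
\end{equation}

Let $\mathcal M$ be convolution in $t$ with a compactly supported mollifier of width $\tau^{-H}$. Define $X$ as the periodic extension of $\Omega\nabla\mathcal M\Pi\psi$. This is a correction and satisfies the stated bounds.

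We can write $(1-\mathcal M)\Pi\psi = \partial_t\psi_1$, where $\psi_1$ is supported in the times $I$, has spectrum in $\abs{\,\cdot\,} \leq 3\tau$, and satisfies $\norm{\psi_1} \lesssim \tau^{-H}$. Put $v_\alpha = \Omega\nabla\psi_1\cdot\nabla w_\alpha$. Every term of $P_bv_\alpha$ other than $\Omega\nabla\partial_t\psi_1\cdot\nabla w_\alpha$ is $O(\tau^{4-H})$ in $L^2$. Hence
\[
\norm{P_bv_\alpha+X\cdot\nabla w_\alpha-f} \lesssim \tau^{-d-6}.
\]

It remains to deal with the side effects $X\cdot\nabla w_\beta$, $\beta \neq \alpha$. Those that do not vanish fall into four cases.

\emph{Case 1: $\tau_\beta < \tau^{1/2}$.} We leave these terms as errors. Their total contribution to $[\,\cdot\,]$ is $O(\tau^{L/2+C})$, which is acceptable for large $L$.

\emph{Case 2: $\beta$ is a neighbour satisfying \eqref{off}.} The spectrum of $X\cdot\nabla w_\beta^\circ$ lies within distance $\tau^\sigma+\tau_\beta^\sigma$ of $\xi_\beta+q$. It is therefore at distance at least $\tau_\beta^{2\sigma}$ from the sphere of radius $\tau_\beta$. Lemma \ref{lemma:elliptic} and Proposition \ref{prop:cgo}(c) give $v_\beta$ with
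\[
\norm{P_bv_\beta+X\cdot\nabla w_\beta} \lesssim \tau^{C-\sigma N_0/4}.
\]

\emph{Case 3: $\beta$ is any other neighbour.} Then \eqref{exceptional} holds and $\abs{t_\beta-t_0} < 1/4$. By \eqref{tail}, we may replace $X\cdot\nabla w_\beta$ by $F = \Omega\nabla\mathcal M\psi\cdot\nabla w_\beta$. This function is supported in the part $\abs T \leq 2$, $\abs Y \leq 1$ of the box of $\alpha$. Its spatial phase has gradient $q+\xi_\beta = -\xi+O(\tau^{1/2})$. Thus $F = \overline E\tilde a$ with $\norm{\tilde a}_{N_0/4,K} \lesssim \tau^C$ for $K = \tau^{1/2}$. Proposition \ref{prop:solve}, at the site of $\alpha$, gives $v_\beta$ with
\[
\norm{P_bv_\beta+X\cdot\nabla w_\beta} \lesssim \tau^{C-\delta N_0/16}.
\]

\emph{Case 4: $\tau_\beta > \tau^{1+5\delta}$.} The spatial frequencies of $X$ are smaller than $K = \tau_\beta^{1-3\delta}$. By Bernstein's inequality and Proposition \ref{prop:cgo}(b), the amplitude of $X\cdot\nabla w_\beta$ at the site of $\beta$ is $O(\tau_\beta^C)$ in the norm $\norm{\,\cdot\,}_{N_0-1,K}$. Proposition \ref{prop:solve}, at that site, gives $v_\beta$ with
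\[
\norm{P_bv_\beta+X\cdot\nabla w_\beta} \lesssim \tau_\beta^{C-\delta N_0/4}.
\]

The $n$th period contains $O(\tau(n)^2)$ labels. For large $N_0$, the errors in Cases 2--4 therefore contribute $O(1)$ to $[\,\cdot\,]$. Let $v$ be the sum of $v_\alpha$ and all the $v_\beta$. There are $O(\tau(J)^C)$ terms. Each is supported in $t \leq J+2$ and, together with its gradient, is $O(\tau(J)^C)$ in $L^2$.
\end{proof}

\begin{prop} \label{prop:linear}
Let $f \in L^2$ be real and supported in $J_0 \leq t \leq J$. There are a real function $v$ supported in $t \leq J+2$ and a finite sum $X = \mathrm{Re}\sum_iX_i$, where the $X_i$ are corrections at sites with $t_0 \leq J+1/2$, such that
\begin{gather*}
[P_bv+X\cdot\nabla w-f] \leq \tfrac1{20}[f], \\
\sum_i\norm{X_i}_{C^l} \leq C_l\tau(J)^{Hl}[f] \ \text{ for all } l \geq 0, \qquad [v]+[\nabla v] \lesssim \tau(J)^{L+C}[f].
\end{gather*}
\end{prop}
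\begin{proof}
Cut $[n,n+1]$ into $\tau(n)$ equal intervals. On the interval starting at $t_1$, apply Lemma \ref{lemma:elliptic} with $N = N_0$ to the part of $f$ with frequencies $\abs{\abs\zeta-\tau(t_1)} \geq \tau(t_1)^{2\sigma}$. Expand the rest in Fourier series and multiply by the partition of unity. Any site whose core meets the interval has $\abs{\tau-\tau(t_1)} \leq 1$, so Lemma \ref{lemma:one} applies to each resulting term.

The $n$th period produces $O(\tau(n)^{d+2})$ terms, each with $\norm g_{L^2} \lesssim \norm f_{L^2([n,n+1]\times\T^d)}$. The total error is therefore $O(\tau(J_0)^{-2}[f])$. The bounds for $X_i$ and $v$ follow by summation, since $L$ is large. Finally take real parts, using that $P_b$ and $w$ are real.
\end{proof}

\section{Decay result}

We now prove Theorem \ref{thm:decay}. The idea is to add the CGO solutions one period at a time, adapting them to the current flow, and to correct the error after each addition.

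For $J \geq J_0$ we will define admissible flows $b_J$ and real functions
\[
u_J = w^J+v_J, \qquad w^J = \sum_{t_\beta<J+1}w_\beta,
\]
supported in $t \leq J+2$. Write $r_J = 1_{\{t\geq J_0\}}P_{b_J}u_J$. We begin with $b_{J_0} = b_0$ and $v_{J_0} = 0$, and construct the first $w_\beta$ from the flow $b_0$.

Given $b_J$ and $u_J$, apply Proposition \ref{prop:linear} to $f = -1_{\{t\leq J\}}r_J$. This gives $v$ and $X$, and we put $b_{J+1} = b_J+X$. Next let $\alpha$ be a label with $J+1 \leq t_\alpha < J+2$. Split
\[
b_{J+1} = b^\sharp+b^\flat,
\]
where $b^\flat$ is the sum of the real parts of all corrections made so far at sites whose parameter exceeds $\tau_\alpha^{1-4\delta}$. Let $w_\alpha$ be given by Proposition \ref{prop:cgo} for the flow $b^\sharp$.

Consider a correction that occurs in $b^\flat$ and does not vanish on $I_\alpha$. Both $\alpha$ and $\bar\alpha$ are neighbours of its site. That site has time at most $J+1/2$, so both labels satisfy \eqref{off}. As in Case 2 above, Lemma \ref{lemma:elliptic} then applies to $-b^\flat\cdot\nabla w_\alpha^\circ$ and the flow $b_{J+1}$. Call the resulting function $z_\alpha$, use complex conjugates for $\bar\alpha$, and set
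\[
v_{J+1} = v_J+v+\sum_{J+1\leq t_\beta<J+2}z_\beta.
\]
Admissibility of $b_{J+1}$ and $b^\sharp$ will be checked below.

For $t \geq J_0$ we now have $r_{J+1} = 1_{\{t>J\}}r_J+F_{J+1}$, where
\begin{gather}
F_{J+1} = (P_{b_J}v+X\cdot\nabla w^J-f)+X\cdot\nabla(v_J+v)+Z_J, \label{newerror} \\
Z_J = \sum_{J+1\leq t_\beta<J+2}P_{b_{J+1}}(w_\beta+z_\beta). \notag
\end{gather}
Put $F_{J_0} = r_{J_0}$ and $\eps_J = [F_J]$, with $\eps_J = 0$ for $J < J_0$. Since $F_J$ is supported in $t \leq J+2$,
\begin{equation} \label{three}
[r_J] \leq \eps_J+\eps_{J-1}+\eps_{J-2}.
\end{equation}

The key point is that the new solutions are more accurate than the old ones. Let $s_0 = 2HN_0$.

\begin{lemma} \label{lemma:gain}
Let $s \geq s_0$. Suppose that the construction has been carried out up to $J+1$ with admissible flows, and that $\eps_j \leq \Gamma\tau(j)^{-s}$ for $J_0 \leq j \leq J$. If $J$ is large enough in terms of $s$ and $\Gamma$, then
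\[
[Z_J] \leq C_{s,\Gamma}\,\tau(J)^{-s-1}, \qquad \norm{z_\alpha}+\norm{\nabla z_\alpha} \leq C_{s,\Gamma}\,\tau(J)^{C-s/2}
\]
for the new labels $\alpha$.
\end{lemma}
\begin{proof}
Write $\tau = \tau_\alpha$ and $N = \lfloor s/2H\rfloor$. By \eqref{three} and Proposition \ref{prop:linear}, the $C^{N+4}$ norms of all corrections made so far add up to at most
\begin{equation} \label{sumcorr}
C_{s,\Gamma}\sum_{j\geq J_0}\tau(j)^{H(N+4)-s} \leq C_{s,\Gamma}\sum_{j\geq J_0}\tau(j)^{4H-s/2}.
\end{equation}
Hence $b^\sharp$ and $b_{J+1}$ are bounded in $C^{N+4}$. The corrections in $b^\flat$ were made at steps $j$ with $\tau(j+1) \geq \tau^{1-4\delta}$, so
\[
\norm{b^\flat}_{L^\infty} \lesssim \tau^{1-(1-4\delta)s}.
\]
This gives the bound for $z_\alpha$. Now
\[
P_{b_{J+1}}(w_\alpha+z_\alpha) = P_{b^\sharp}w_\alpha+b^\flat\cdot\nabla(w_\alpha-w_\alpha^\circ)+(P_{b_{J+1}}z_\alpha+b^\flat\cdot\nabla w_\alpha^\circ).
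\]

The field $b^\sharp-b_0$ is bounded in $C^4$ and has spectrum in $\abs\zeta \leq 3\tau^{1-4\delta}$. By Bernstein's inequality, $b^\sharp$ is $(N',\tau^{1-3\delta})$-regular for every $N'$. By Proposition \ref{prop:cgo}(b), the first term is therefore smaller than any prescribed power of $\tau^{-1}$.

By Proposition \ref{prop:cgo}(c) and Lemma \ref{lemma:elliptic}, the other two terms have norm
\[
\lesssim \tau^{C-(1-4\delta)s-\sigma N/2} \leq \tau^{C-s-\sigma s/16H}.
\]
Here we used $N \geq s/4H$ and took $\delta \leq \sigma/64H$. The weight in $[\,\cdot\,]$ and the sum over labels cost a factor $\tau^{L+2}$. Since $\sigma s/16H \geq \sigma N_0/8$, the claim follows for large $N_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
We first show by induction that, for large $J_0$, the construction never stops and $\eps_J \leq \tau(J)^{-s_0}$. For $J = J_0$ this follows from Proposition \ref{prop:cgo}(b), since $b_0$ is smooth.

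Assume the bound up to $J$. The estimate \eqref{sumcorr} uses only Proposition \ref{prop:linear} at the steps $j \leq J$. With $s = s_0$ and $\Gamma = 1$, it shows that $b_{J+1}$ and all the flows $b^\sharp$ are admissible. Thus the next step is defined and Lemma \ref{lemma:gain} applies. The increments of $v_j$, and their gradients, have total size in $[\,\cdot\,]$ at most
\begin{equation} \label{vsum}
O\Big(\sum_{j\geq J_0}\tau(j)^{L+C-s_0/2}\Big) = O(\tau(J_0)^{-2}).
\end{equation}
Since $\norm X_{L^\infty} \lesssim [r_J]$, the second term in \eqref{newerror} contributes at most $[r_J]/20$. Consequently
\begin{equation} \label{recursion}
\eps_{J+1} \leq \tfrac1{10}(\eps_J+\eps_{J-1}+\eps_{J-2})+[Z_J].
\end{equation}
We have $[Z_J] \lesssim \tau(J)^{-s_0-1}$ and $\tau(J+1)/\tau(J-2) \to 1$, so the induction closes for large $J_0$.

Now fix $J_0$. Suppose that $\eps_J = O(\tau(J)^{-s})$ as $J \to \infty$, for some $s \geq s_0$. Then $[Z_J] = O(\tau(J)^{-s-1})$ by Lemma \ref{lemma:gain}, and \eqref{recursion} gives $\eps_J = O(\tau(J)^{-s-1})$. Thus $\eps_J$ decays faster than every power of $J$. By Proposition \ref{prop:linear}, $b_J$ converges in $C^\infty$ to some $b \in \mathcal F$. By \eqref{vsum}, $v_J$ and $\nabla v_J$ converge in $[\,\cdot\,]$. Since $[r_J] \to 0$, the limit
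\[
u = \sum_\beta w_\beta+v_\infty
\]
solves $P_bu = 0$ for $t > J_0$. It is smooth there by parabolic regularity, and its $L^2$ norm on the $n$th period is $O(\tau(n)^C)$.

To see that $u \neq 0$, take a site with $J_0+2 \leq t_0 \leq J_0+3$, any $\zeta$ as in Lemma \ref{lemma:choice}, and the corresponding label $\alpha$. If $\beta \neq \alpha$ and $I_\beta$ meets $I_\alpha$, then $\beta$ is a neighbour and $\abs{\tau_\beta-\tau} \leq 1$. Either of \eqref{off}, \eqref{exceptional} then gives $\abs{\xi_\beta-\xi_\alpha} \geq \tau^{3\sigma}/2$, where in the second case we use $\abs{\zeta+\xi_\alpha} \geq \tau^{3/4}$. Project $u$ to the frequencies within distance $\tau^\sigma$ of $\xi_\alpha$. By Proposition \ref{prop:cgo}(c) and \eqref{vsum}, the result differs from $w_\alpha$ by $O(\tau^{-2})$ in $L^2(I_\alpha\times\T^d)$. On the other hand $\norm{w_\alpha} \gtrsim \tau^{-1}$ by Proposition \ref{prop:cgo}(a).

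Define $\theta$ by \eqref{subst}. Its $L^2(\T^d)$ norm is nonincreasing, so the bound for $u$ gives $\norm{\theta(t)}_{L^2} = O(\exp(-ct^{2m+1}))$ for $t \geq J_0+1$. Translate time by the integer $J_0+1$, which preserves $b$, and multiply $\theta$ by a small constant. This yields the required solution.

Finally, \eqref{sumcorr} shows that $\norm{b-b_0}_{C^{N_0}} \to 0$ as $J_0 \to \infty$. Since $N_0$ may be arbitrarily large, density follows from Lemma \ref{lemma:generic}.
\end{proof}

\section{Floquet solutions}

Let $M_b$ be the map $\theta(0) \mapsto \theta(1)$ on complex $L^2(\T^d)$. It is compact, and it is injective by backward uniqueness for \eqref{ad}, see \cite{poon}. The initial values of Floquet solutions are its generalized eigenvectors. Since $b$ is divergence free and periodic, $M_b^* = M_{\check b}$, where $\check b(t,x) = -b(-t,x)$.

\begin{proof}[Proof of Theorem \ref{thm:floquet}]
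Let $b$ and $\theta$ be as in Theorem \ref{thm:decay}, and let $W$ be the span of the vectors $\theta(n) = M_b^n\theta(0)$, $n \geq 0$. Every $f \in W$ satisfies $\norm{M_b^nf}_{L^2}^{1/n} \to 0$. If $W$ were finite dimensional, $M_b$ would be nilpotent on $W$, contrary to injectivity.

For $f \in W$, the series $\sum_{n\geq0}z^{-n-1}M_b^nf$ continues $(z-M_b)^{-1}f$ holomorphically to all $z \neq 0$. The Riesz projections of $M_b$ at its nonzero eigenvalues therefore vanish on $W$. Taking adjoints, $W$ is orthogonal to every generalized eigenvector of $M_{\check b}$. So $\check b$ has the stated property. The map $b \mapsto \check b$ is a homeomorphism of $\mathcal F$, and hence these flows are dense.
\end{proof}

\begin{remark}
Let $d = 2$, and let $b$ and $\theta$ be as in Theorem \ref{thm:decay}. The fields $(b,0)$ and $(b,\theta)$ both solve the Navier--Stokes equations on $\T^3$ with viscosity $\kappa$, zero pressure, and the same force $(\partial_tb+b\cdot\nabla b-\kappa\Delta b,0)$. Thus there are smooth periodic forces, arbitrarily close to zero in $C^\infty$, for which a periodic solution attracts a different solution at the rate $e^{-t^p}$.
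\end{remark}

\end{document}
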